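# A Courcelle theorem for isomorphism, in every arity and for set systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Courcelle-type theorems decide a monadic second-order property of a structure presented by a term. We show that one can also decide whether two terms present isomorphic structures, and compute a canonical form, in fixed-parameter time. The theorem applies to every family of subsets of an $n$-element set that is recognised by a $k$-state automaton on a tree. The running time is $f(k)\,n^{O(1)}$, and the trees of the two inputs need not be related.

We instantiate this for relational structures of bounded clique-width in any arity, for all structures and set systems definable in trees, for Boolean functions computed by circuits of bounded tree-width, and for linear codes and matroids of bounded branch-width over finite fields. The proof combines a Feferman–Vaught–Mostowski theorem with a connectivity function defined for arbitrary set systems.

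## 1 Introduction

Feferman–Vaught–Mostowski (FVM) theorems describe the logical type of a composite structure in terms of the types of its parts. They underlie Courcelle's theorem and its variants [7, 8, 16]. Jakl, Marsden and Shah [13] give an abstract form of this argument. Their algorithm takes a term over finitely many operations on relational structures of any arity, and decides a property that respects a compositional equivalence of finite index.

This leaves out the most basic question about such a presentation: do two given terms denote the same structure? Isomorphism has infinite index, and terms for isomorphic structures can have unrelated shapes, so no automaton on the terms answers it.

For graphs the question is well studied. Isomorphism is in polynomial time for bounded tree-width [4], and Lokshtanov, Pilipczuk, Pilipczuk and Saurabh proved it fixed-parameter tractable [14]. Grohe and Schweitzer gave a polynomial algorithm for bounded rank-width, equivalently clique-width [11], and asked how far it extends to other connectivity functions. Grohe and Neuen improved the time to $n^{O(k)}$ and asked for a fixed-parameter algorithm [10]. Siebertz recently showed that decompositions of such graphs are definable in monadic second-order logic (MSO) [19], but these depend on a guessed colouring. The rank-width algorithms use the adjacency matrix. We know of no published algorithm, even one that is polynomial for each fixed width, for ternary structures of bounded clique-width or for the set systems considered here.

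Our aim is an isomorphism theorem as general as the automata behind Courcelle's theorem. We prove that **every set system recognised by a $k$-state automaton on a tree can be canonised in time $f(k)\,n^{O(1)}$** (theorem 5.2). The family of sets may be exponentially large. Graphs are the simplest special case, and the proof does not pass through them.

Firstly, we attach to every set system an invariant submodular function that measures its cuts. It is the cut-rank of the Hessian of the generating polynomial. Secondly, we use it to construct an isomorphism-invariant family of $O(n^3)$ subsets that contains a decomposition of bounded width. Here the FVM theorem has a new role: it shows that the optimal solutions of certain definable problems fall into boundedly many clusters, and averaging over a cluster gives an invariant cut.

With this family in hand, dynamic programming gives a canonical form. The plan of canonising through a small invariant family is due to Otachi and Schweitzer [17] and to [14]. Other borrowed ideas are credited where they are used. All proofs are in appendix A.

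## 2 Preliminaries

### 2.1 Set systems and diagrams

A *set system* is a pair $(V,\mathcal S)$ with $\mathcal S\subseteq 2^V$ and $n=|V|\ge1$. Elements may carry integer colours. An *isomorphism* is a colour-preserving bijection of ground sets that maps one family onto the other.

A *diagram with $k$ states* consists of an ordered binary tree with leaf set $V$, a map $\{0,1\}\to[k]$ at each leaf, a table $[k]^2\to[k]$ at each inner node, and a set of accepting states. It presents the family of those $X\subseteq V$ whose indicator vector evaluates to an accepting state at the root. Diagrams for tuples of sets are defined in the same way. A *node set* is the set of leaves below a node.

For $A,A'\subseteq Q\subseteq V$, write $A\equiv_Q A'$ if
$$A\cup Z\in\mathcal S\iff A'\cup Z\in\mathcal S\qquad\text{for all }Z\subseteq V\setminus Q.$$
Let $\mathcal N(Q)$ be the set of classes, and call $\iota(Q)=|\mathcal N(Q)|$ the *index* of $Q$. Node sets have index at most $k$. For disjoint $P,Q$, union induces a map $\mathcal N(P)\times\mathcal N(Q)\to\mathcal N(P\cup Q)$. Such measures of cuts in set systems are studied by Bojańczyk [6].

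From now on a set system is given by a diagram with $k$ states. We use three conventions.

- *Bounded* means bounded by a computable function of $k$ and any other stated parameters.
- *Efficiently* means in time a bounded multiple of a polynomial of absolute degree.
- A construction is *invariant* if, for fixed $k$, it commutes with isomorphisms and does not depend on the diagram.

### 2.2 Composition

We use formulas with set variables, atoms $\mathcal S(X)$ and $X\subseteq Y$, Boolean connectives, and the quantifiers "for some $X$" and "for an odd number of $X$". The index of a formula on $Q$ is defined as above, using tuples of subsets. The following combines the usual FVM argument with the usual dynamic programming [3, 16].

**Lemma 2.1.** *Let $\varphi$ be a formula, with some of its free variables possibly fixed as parameters.*

1. *The index of $\varphi$ on any $Q\subseteq V$ is bounded in terms of $\varphi$ and $\iota(Q)$.*
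2. *Given rational weights for the membership of each element in each variable, we can efficiently compute the least weight of a satisfying assignment, the number of assignments attaining it, and one of them.*

Part 1 holds for every cut, whether or not the diagram displays it.

### 2.3 Cut-rank

Let $H$ be a symmetric $V\times V$ matrix over a field. The *order* of $X\subseteq V$ is $\rho(X)=\operatorname{rank}H[X,V\setminus X]$. A *base* of $X$ is the row set of an invertible $\rho(X)\times\rho(X)$ submatrix of $H[X,V\setminus X]$. We use the following standard facts. For (C2) see [18]; (C4) is the convexity of the Lovász extension [15].

**(C1)** $\rho(X)=\rho(V\setminus X)$, $\rho(\emptyset)=0$ and $\rho(\{v\})\le1$.

**(C2)** Both $\rho(X\cap Y)+\rho(X\cup Y)$ and $\rho(X\setminus Y)+\rho(Y\setminus X)$ are at most $\rho(X)+\rho(Y)$.

**(C3)** If $S$ is a base of $X$, then $\rho(Z)\ge|S\cap Z|$ for all $Z\subseteq X$. Any set containing the rows and avoiding the columns of the corresponding submatrix has order at least $\rho(X)$.

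**(C4)** Let $h$ be submodular on the subsets of $W$, with $h(\emptyset)=0$. Let $X\subseteq W$ be random, with *marginals* $p(v)=\Pr[v\in X]$ and *threshold sets* $Z_\theta=\{v:p(v)>\theta\}$. Then $\int_0^1h(Z_\theta)\,d\theta\le\mathbb E\,h(X)$.

## 3 A connectivity function for set systems

We need a submodular substitute for the index. Put
$$F=\sum_{S\in\mathcal S}\ \prod_{v\in S}x_v\ \in\ \mathbb F_2[x_v:v\in V].$$
Let $H=(\partial_u\partial_vF)_{u,v\in V}$, a symmetric matrix over the field $\mathbb F_2(x)$. From now on $\rho$ is its cut-rank function, which is invariant. The rank of a mixed Hessian goes back to Abelson's lower bound for communication [1]. For multilinear polynomials it also gives an upper bound.

**Theorem 3.1.** *For all $X\subseteq V$,*
$$\rho(X)\le\iota(X)\le2^{2^{2^{\rho(X)}}}.$$
*For each $j$, the statements "$\rho(X)=j$" and "$S$ is a base of $X$ of size $j$" are expressed by formulas computable from $j$.*

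In particular node sets have order at most $k$, and bounded order is the same as bounded index. The diagram therefore provides balanced cuts, although not invariant ones.

**Lemma 3.2.** *Let $w$ be non-negative weights on $W\subseteq V$.*

1. *If no element has weight above $\frac23w(W)$, some node set $Y$ has $\frac13w(W)\le w(W\cap Y)\le\frac23w(W)$.*
2. *For each $h$, we can efficiently partition $W$ into at most $2^h$ pieces of order at most $\rho(W)+hk$, each of which is a singleton or has weight at most $(2/3)^hw(W)$.*

## 4 Invariant splits

A *split* of $W\subseteq V$ is a partition of $W$ into at least two non-empty parts. Its *width* is the largest order of a union of parts. The partition *generated* by some subsets of $W$ consists of the atoms of the Boolean algebra they generate. Fix
$$r_0=18k+3,\qquad d=64(r_0+6k),\qquad \ell=d+2r_0 .$$

### 4.1 A motivating example

Let $\mathcal S$ be the edge set of a long cycle. No binary split of $V$ is invariant, so we try every $v$ and pass to $V\setminus\{v\}$. The two ends of the remaining path are now distinguished, and invariant splits become available.

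Now let $\mathcal S$ consist of all sets of even size. Removing elements never distinguishes anything, and trying all choices repeatedly would produce all $2^n$ subsets. Here the sets $V\setminus\{v\}$ overlap heavily. The partition they generate, into singletons, is itself a split of small width.

We show that these two cases are exhaustive. Either the boundary of a set is concentrated somewhere and gives an invariant split, or it is spread uniformly, and then overlaps with other uniform sets give one.

### 4.2 Clusters from the FVM theorem

**Lemma 4.1.** *Let $W\subseteq V$ carry non-negative rational weights $w$, let $m\ge1$, let $R\subseteq\{0,\dots,m\}^2$, and let $\eta>0$ be rational. Suppose that*
$$\mathcal F=\{X\subseteq W:(\rho(X),\rho(W\setminus X))\in R\}$$
*is non-empty, and let $\mathcal M$ consist of its members of least weight. Then $\mathcal M$ has a partition into* clusters, *invariant given $(W,w,m,R,\eta)$, such that:*

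1. *$w(X\triangle X')\le\eta\,w(W)$ for $X,X'$ in the same cluster;*
2. *the number of clusters is bounded in terms of $k,m,\eta$;*
3. *the marginals of the uniform distribution on each cluster are efficiently computable.*

Through (C4), each cluster yields a threshold set of small order. We use this twice.

### 4.3 Sets of large order

The first use stops orders from growing during the recursion. The last step of its proof adapts the uncrossing of stable separations in [14].

**Proposition 4.2.** *If $\rho(W)=r>r_0$, we can compute an invariant split of $W$ into parts of order at most $r$. The number of parts is bounded, and the computation is efficient, in terms of $k$ and $r$.*

### 4.4 Uniform sets

**Definition 4.3.** Let $|W|=s\ge10$ and $\rho(W)\le r_0$. Call $W$ *uniform* if there is no $X\subseteq W$ with $|X|\le9s/10$ and $\rho(W\setminus X)<\rho(X)\le\ell$.

Uniformity can be tested efficiently by lemma 2.1. It implies:

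**(U)** If $X\subseteq W$ has $s/10\le|X|\le9s/10$, and $X$ and $W\setminus X$ have order at most $\ell$, then $\rho(X)=\rho(W\setminus X)$.

**Proposition 4.4.** *If $|W|\ge10$, $\rho(W)\le r_0$ and $W$ is not uniform, we can efficiently compute an invariant split of $W$ of bounded width.*

Let $W$ be uniform of size $s$. Call $A\subseteq W$ *loose in $W$* if one of the following holds.

**(L1)** $|A|\ge s/2$, and $A=W\cap W'$ for some uniform $W'$ of size $s$.

**(L2)** $|A|\le s/2$, and $\rho(W\setminus A)\le\rho(W)$.

**Proposition 4.5.** *Every Boolean combination, within $W$, of any number of loose subsets has order at most $192d$. If two uniform sets have the same size, their intersection is loose in at least one of them.*

### 4.5 The family of splits

Start with $\mathcal W=\{V\}$. For $s=n,n-1,\dots,2$, treat each $W\in\mathcal W$ of size $s$ by the first applicable rule, and add all resulting parts to $\mathcal W$. Write $\mathcal U_s$ for the uniform members of size $s$.

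- **(R0)** If $s<10$, split $W$ into singletons.
- **(R1)** If $\rho(W)>r_0$, use proposition 4.2.
- **(R2)** If $W$ is not uniform, use proposition 4.4.
- **(R3)** If some $W'\in\mathcal U_s\setminus\{W\}$ has $W\cap W'$ non-empty and loose in $W$, use the partition generated by all such intersections.
- **(R4)** Otherwise, use all the splits $\{\{v\},W\setminus\{v\}\}$ with $v\in W$.

Only (R4) gives more than one split. By proposition 4.5, the sets of a given size that reach it are pairwise disjoint.

**Theorem 4.6.** *The family $\mathcal W$ and its splits are invariant and efficiently computable. All the splits have bounded width, and $|\mathcal W|=O(n^3)$.*

## 5 Canonisation

A split from (R3) can have many parts, and we cannot try all their orderings. The next lemma shows that they fall into boundedly many classes of interchangeable parts. The first step of its proof, contracting all but boundedly many factors of a tensor, follows an idea of Draisma and Kuttler [9].

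**Lemma 5.1.** *Let $g:\Sigma_1\times\dots\times\Sigma_m\to\mathbb F_2$, where each $\Sigma_i$ is an initial segment of $[M]$. Suppose that for every $J\subseteq[m]$, the matrix of $g$ between the arguments in $J$ and the remaining arguments has rank at most $M$. Then $[m]$ has a partition into a number of classes bounded in terms of $M$, such that for $i,j$ in one class, $\Sigma_i=\Sigma_j$ and exchanging arguments $i$ and $j$ preserves $g$.*

The *code* of a diagram lists its tree, leaf maps, leaf colours, tables and accepting states, and omits the names of the leaves.

**Theorem 5.2 (main theorem).** *There are computable functions $f,M$ and an algorithm with the following property. Given $k$ and a $k$-state diagram for a coloured set system, it computes in time $f(k)\,n^{O(1)}$ a diagram with $M(k)$ states for the same system. For fixed $k$, two outputs have the same code if and only if the two set systems are isomorphic.*

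Here colours have $O(\log n)$ bits. When the codes agree, matching the leaves from left to right is an isomorphism. The order of the leaves is therefore a canonical labelling.

## 6 Courcelle theorems for isomorphism

### 6.1 Relational structures

We use deterministic transductions in counting MSO (CMSO), as in [7].

**Corollary 6.1.** *Let $\Phi$ be a CMSO transduction from labelled ordered binary trees to structures over any finite relational signature. Given $\Phi$ and a tree $t$, a canonical labelling of $\Phi(t)$ can be computed in time $f(\Phi)\,|t|^{O(1)}$. In particular, $\Phi(t)\cong\Phi(t')$ is decidable in fixed-parameter time.*

This covers both presentations treated in [13]. For their clique-width terms, an automaton decides whether a tuple of leaves is in a relation by following the colours of those leaves. For tree-width terms, definability of the evaluation map is classical [7].

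As in [13], the term is part of the input. With randomisation it can be omitted.

**Proposition 6.2.** *Given $k$ and an explicit list of a family $\mathcal S$ that has some $k$-state diagram, a zero-error randomised algorithm finds a diagram with a bounded number of states in expected fixed-parameter time. Hence in corollary 6.1 the input may be $\Phi(t)$ in place of $t$.*

### 6.2 Solution spaces and Boolean functions

**Corollary 6.3.** *The following problems are fixed-parameter tractable.*

1. *Given graphs $G,G'$ and a CMSO formula $\varphi(X)$, decide whether some bijection $V(G)\to V(G')$ maps the solutions of $\varphi$ in $G$ onto those in $G'$. The parameter is $|\varphi|$ plus the clique-width of the graphs.*
2. *Given two Boolean circuits, decide whether they compute the same function up to a permutation of the variables. The parameter is their tree-width.*
3. *The same for two ordered binary decision diagrams, with possibly different variable orders. The parameter is their width, with every variable read on every path.*

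These are questions about the objects defined, and the graphs or circuits themselves need not be isomorphic. Without a width bound, problem 2 is coNP-hard [2].

### 6.3 Codes and matroids

**Corollary 6.4.** *Permutation equivalence of linear codes over $\mathbb F_q$, and isomorphism of matroids represented over $\mathbb F_q$, are fixed-parameter tractable in $q$ and the branch-width. No decomposition need be given.*

## 7 Conclusion

The finite-state hypothesis behind Courcelle's theorem also suffices for canonisation in fixed-parameter time. This holds for relations of every arity and for arbitrary predicates on sets.

We have not optimised $f$, which is very large, or the degree of the polynomial. Our algorithm uses composition as well as submodularity, so it does not apply to connectivity functions given only by an oracle. We also leave open whether counting logic with boundedly many variables identifies the structures of corollary 6.1, as it does for graphs [10]. In the language of game comonads, this asks whether Kleisli isomorphism for a suitable pebbling comonad implies isomorphism on each such class.

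## References

1. H. Abelson. Lower bounds on information transfer in distributed computations. *J. ACM* 27, 1980.
2. M. Agrawal, T. Thierauf. The formula isomorphism problem. *SIAM J. Comput.* 30, 2000.
3. S. Arnborg, J. Lagergren, D. Seese. Easy problems for tree-decomposable graphs. *J. Algorithms* 12, 1991.
4. H. L. Bodlaender. Polynomial algorithms for graph isomorphism and chromatic index on partial $k$-trees. *J. Algorithms* 11, 1990.
5. H. L. Bodlaender. A linear-time algorithm for finding tree-decompositions of small treewidth. *SIAM J. Comput.* 25, 1996.
6. M. Bojańczyk. The category of MSO transductions. Preprint, 2023.
7. B. Courcelle, J. Engelfriet. *Graph Structure and Monadic Second-Order Logic.* Cambridge University Press, 2012.
8. B. Courcelle, J. A. Makowsky, U. Rotics. Linear time solvable optimization problems on graphs of bounded clique-width. *Theory Comput. Syst.* 33, 2000.
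9. J. Draisma, J. Kuttler. Bounded-rank tensors are defined in bounded degree. *Duke Math. J.* 163, 2014.
10. M. Grohe, D. Neuen. Canonisation and definability for graphs of bounded rank width. arXiv:1901.10330.
11. M. Grohe, P. Schweitzer. Isomorphism testing for graphs of bounded rank width. FOCS 2015; arXiv:1505.03737.
12. P. Hliněný, S. Oum. Finding branch-decompositions and rank-decompositions. *SIAM J. Comput.* 38, 2008.
13. T. Jakl, D. Marsden, N. Shah. A game comonadic account of Courcelle and Feferman–Vaught–Mostowski theorems. arXiv:2205.05387.
14. D. Lokshtanov, M. Pilipczuk, M. Pilipczuk, S. Saurabh. Fixed-parameter tractable canonization and isomorphism test for graphs of bounded treewidth. FOCS 2014; arXiv:1404.0818.
15. L. Lovász. Submodular functions and convexity. In *Mathematical Programming: The State of the Art*, Springer, 1983.
16. J. A. Makowsky. Algorithmic uses of the Feferman–Vaught theorem. *Ann. Pure Appl. Logic* 126, 2004.
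17. Y. Otachi, P. Schweitzer. Reduction techniques for graph isomorphism in the context of width parameters. arXiv:1403.7238.
18. S. Oum, P. Seymour. Approximating clique-width and branch-width. *J. Combin. Theory Ser. B* 96, 2006.
19. S. Siebertz. Definable decompositions for graphs of bounded cliquewidth. arXiv:2611.36387.

## A Omitted Proofs

### A.1 Proofs for section 2

**Proof of lemma 2.1.** We induct on $\varphi$. The atom $\mathcal S(X)$ has index $\iota(Q)$, and $X\subseteq Y$ has index at most two. Boolean connectives at most multiply indices. Consider a quantifier over $X$ in front of $\psi$. The class of a tuple $\bar A$ on $Q$ is determined by the $\psi$-classes of the tuples $(\bar A,A)$ with $A\subseteq Q$. For the existential quantifier we record which classes occur, and for the parity quantifier which occur an odd number of times. Either way the index grows at most exponentially. Fixing parameters does not increase it.

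The same constructions on states give a diagram for $\varphi$ on the given tree, with boundedly many states. For each node and state, compute bottom-up the least weight of a partial assignment reaching that state, the number of such assignments, and one of them. ∎

### A.2 Proofs for section 3

**Lemma A.1.** *Let $L$ be a field of characteristic two. If a family of multilinear polynomials over $L$ has Jacobian of rank $t$ over $L(x)$, its $L$-span has dimension at most $2^t$.*

*Proof.* Fix a monomial order. Choose a basis $a_1,\dots,a_m$ of the span with distinct leading monomials $x^{S_1},\dots,x^{S_m}$ and leading coefficients $1$. The indicator vectors of the $S_i$ are distinct, so their rank $t'$ over $\mathbb F_2$ satisfies $m\le2^{t'}$.

Choose an invertible $t'\times t'$ submatrix of their incidence matrix, and consider the corresponding minor of $(x_v\partial_va_i)$. The operator $x_v\partial_v$ keeps the monomials containing $x_v$ and deletes the others. So the coefficient in this minor of the product of the chosen leading monomials is the determinant of the submatrix, which is non-zero. Hence $t\ge t'$. ∎

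**Proof of theorem 3.1.** Let $R$ be the rank over $\mathbb F_2$ of the matrix with entries $[A\cup Z\in\mathcal S]$, for $A\subseteq X$ and $Z\subseteq V\setminus X$. Then $R\le\iota(X)\le2^R$. Write $F=\sum_{j\le R}a_jb_j$, where the $a_j$ are linearly independent multilinear polynomials in the variables of $X$, and the $b_j$ are such polynomials in the other variables. Then $H[X,V\setminus X]=\sum_j\nabla a_j\,(\nabla b_j)^{\mathsf T}$, so $\rho(X)\le R$.

Let $L=\mathbb F_2(x_v:v\notin X)$. For $v\notin X$, view $\partial_vF=\sum_ja_j\,\partial_vb_j$ as a multilinear polynomial over $L$. The Jacobian of this family is $H[V\setminus X,X]$. By lemma A.1 its span has dimension at most $2^{\rho(X)}$. The $a_j$ remain independent over $L$, so this dimension is the rank of $(\partial_vb_j)$. A second application of lemma A.1 gives $R\le2^{2^{\rho(X)}}$.

For definability, take distinct elements $u_1,\dots,u_j,v_1,\dots,v_j$. In characteristic two,
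$$\det(H_{u_av_b})=\sum_\pi\prod_aH_{u_av_{\pi(a)}}.$$
The coefficient of $\prod_vx_v^{e(v)}$ is the parity of the number of tuples $(\pi,S_1,\dots,S_j)$ such that $u_a,v_{\pi(a)}\in S_a\in\mathcal S$ and each $v$ lies in exactly $e(v)$ of the sets $S_a\setminus\{u_a,v_{\pi(a)}\}$. A function $e:V\to\{0,\dots,j\}$ is described by $j$ sets. Thus non-vanishing of the determinant is expressible, and both statements follow. ∎

**Proof of lemma 3.2.** For part 1, start at the root and move to the heavier child until the weight is at most $\frac23w(W)$.

For part 2, perform $h$ rounds, cutting each non-singleton piece by a node set. Use part 1 for that piece, unless it has an element with more than two thirds of its weight, in which case cut off that element. Discard empty pieces. By (C2), each round raises orders by at most $k$. ∎

### A.3 Proofs for section 4

**Proof of lemma 4.1.** Put $g(X)=(\rho(X),\rho(W\setminus X))$ if $X\subseteq W$ and both values are at most $m$, and $g(X)=\bot$ otherwise. Write $X\approx_QX'$ if
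$$g((X\cap Q)\cup Z)=g((X'\cap Q)\cup Z)\qquad\text{for all }Z\subseteq V\setminus Q.$$
By lemma 2.1 and theorem 3.1, the number of classes is bounded in terms of $m$ and $\rho(Q)$. Let $\nu$ be the resulting bound for $\rho(Q)\le m$. It depends only on $m$.

*Exchange.* Suppose $X,X'\in\mathcal M$ and $X\approx_QX'$. Replacing $X\cap Q$ by $X'\cap Q$ in $X$ preserves $g$, so $w(X'\cap Q)\ge w(X\cap Q)$ by minimality. By symmetry the two weights are equal.

*Diameter.* Put $\delta=\eta\,w(W)/\nu$, and join $X,X'\in\mathcal M$ when $w(X\triangle X')\le\delta$. The clusters are the connected components of this graph, so they are invariant.

Fix $X_0\in\mathcal M$. By exchange with $Q=X_0$, the distance
$$w(X\triangle X_0)=2w(X_0)-2w(X\cap X_0)$$
takes at most $\nu$ values on $\mathcal M$. It changes by at most $\delta$ along an edge. So it is at most $\nu\delta$ on the cluster of $X_0$, which proves part 1.

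*Number.* Since $\mathcal F$ is non-empty, $\rho(W)\le2m$. By lemma 3.2, partition $W$ into boundedly many pieces of bounded order, each a singleton or of weight at most $\delta/(4m)$. Call $X,X'\in\mathcal M$ *similar* if $X\approx_QX'$ for every piece $Q$, and they agree on singleton pieces. There are boundedly many similarity classes. We show that similar sets are at distance at most $\delta$.

By (C3), there is a set $S$ of at most $4m$ elements such that every $Z\subseteq W$ agreeing with $X$ on $S$ satisfies
$$\rho(Z)\ge\rho(X)\quad\text{and}\quad\rho(W\setminus Z)\ge\rho(W\setminus X).$$
Let $X''$ agree with $X$ on the pieces meeting $S$, and with $X'$ on the others. By exchange, $g(X'')=g(X)$ and $w(X'')=w(X)$.

Both $X\cap X''$ and $X\cup X''$ agree with $X$ on $S$. Submodularity of $Z\mapsto\rho(Z)$ and of $Z\mapsto\rho(W\setminus Z)$ therefore gives $g(X\cap X'')=g(X)$. Minimality now forces $w(X\triangle X'')=0$. The sets $X''$ and $X'$ differ only on at most $4m$ non-singleton pieces. Hence $w(X\triangle X')\le\delta$. Each cluster is thus a union of similarity classes, which proves part 2.

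*Computation.* The relation $\approx_Q$ is definable. We find representatives of its classes by repeatedly asking for a set inequivalent to those already found. Each similarity class then consists of the least-weight solutions of a formula with boundedly many parameters. Lemma 2.1 counts its members, and those containing a given element.

The same lemma gives the distance between two classes: minimise first $w(X)+w(X')$ and then $w(X\triangle X')$, using a third variable for $X\triangle X'$ and scaled weights. These distances determine the clusters, and the counts give the marginals. ∎

**Proof of proposition 4.2.** Let $w(v)$ be the fraction of the bases of $W$ that contain $v$. These weights are invariant, and computable by lemma 2.1. We have $w(W)=r$ and, by (C3), $w(X)\le\rho(X)$ for all $X\subseteq W$. The function
$$e(X)=\rho(X)+\rho(W\setminus X)-r$$
is non-negative and submodular on the subsets of $W$, and $e(\emptyset)=0$.

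For a node set $Y$, (C2) gives
$$\rho(W\cap Y)\le r+k-\rho(W\cup Y),\qquad\rho(W\setminus Y)\le r+k-\rho(Y\setminus W).$$
Also $r\le\rho(W\cup Y)+\rho(Y\setminus W)$, because $V\setminus W$ is the union of $V\setminus(W\cup Y)$ and $Y\setminus W$. Thus $e(W\cap Y)\le2k$.

Choose $Y$ by lemma 3.2(1). Both $W\cap Y$ and $W\setminus Y$ have weight, and hence order, at least $r/3$. So $W\cap Y$ belongs to
$$\mathcal F=\{X\subseteq W:\ e(X)\le2k,\ \ \rho(X),\rho(W\setminus X)\le2r/3+2k\}.$$
For every $X\in\mathcal F$, both $X$ and $W\setminus X$ have weight at least $r/3-2k$.

Apply lemma 4.1 with $m=r+2k$ and $\eta=1/(4r)$, and consider one cluster. By (C4), some $\theta\in[\frac14,\frac34]$ has $e(Z_\theta)\le4k$. Fix $X$ in the cluster, and let $X'$ be a uniformly random member. Each element of $X\triangle Z_\theta$ lies in $X\triangle X'$ with probability at least $\frac14$. Hence
$$w(X\triangle Z_\theta)\le4\,\mathbb E\,w(X\triangle X')\le1 .$$
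It follows that
$$\rho(Z_\theta)=r+e(Z_\theta)-\rho(W\setminus Z_\theta)\le r+4k-(r/3-2k-1)<r,$$
and likewise $\rho(W\setminus Z_\theta)<r$. Let $Z$ be the largest threshold set of the cluster for which both orders are below $r$.

Call $Z\subseteq W$ *linked* if no set between $Z$ and $W$ has smaller order. If $Z$ is not linked, replace it by the smallest set $Z'$ of minimum order between $Z$ and $W$. This set is unique by (C2), and computable by lemma 2.1. By (C2) again,
$$\rho(W\setminus Z')+\rho(Z)\le\rho(W\setminus Z)+\rho(Z'),$$
so the orders of both sides decrease. If $Z$ is linked but $W\setminus Z$ is not, do the same to $W\setminus Z$. This invariant process ends with two linked sides of order below $r$. Neither side is $W$, so both are non-empty.

Take the partition generated by these bipartitions, one for each cluster. For $P\subseteq W$ and linked $Z$,
$$\rho(P\cap Z)\le\rho(P)+\rho(Z)-\rho(P\cup Z)\le\rho(P).$$
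Each part is obtained from $W$ by intersecting with linked sets, so it has order at most $r$. ∎

**Proof of proposition 4.4.** Let $s=|W|$ and
$$\mathcal F=\{X\subseteq W:\rho(W\setminus X)<\rho(X)\le\ell\}.$$
Its smallest members have size at most $9s/10$. Apply lemma 4.1 with unit weights, $m=\ell$ and $\eta=1/(40\ell)$. Consider a cluster, with marginals $p$. For any member $X$, the average of $p$ over $W\setminus X$ is at most $10\eta$. So $\min p\le1/(4\ell)$.

We claim that $\max p\ge1/(2\ell)$. Fix a base $S_X$ of each $X\in\mathcal F$. Suppose $X,X'\in\mathcal F$ have $S_X\cap X'=\emptyset$ and $S_{X'}\cap X=\emptyset$. Then (C3) and (C2) give
$$\rho(X)+\rho(X')\le\rho(X\setminus X')+\rho(X'\setminus X)\le\rho(W\setminus X')+\rho(W\setminus X)<\rho(X)+\rho(X'),$$
which is absurd. So, of any two members, one meets the base of the other. For two independent random members of the cluster, this event has probability at most $2\ell\max p$. The claim follows.

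For $\theta\in[\frac1{4\ell},\frac1{2\ell})$, the set $Z_\theta$ is therefore a non-empty proper subset of $W$. By (C4), one of these sets has order at most $4\ell^2$. For each cluster, select the largest non-empty proper threshold set of order at most $4\ell^2$. These boundedly many sets generate an invariant split, whose width is bounded by (C2). ∎

**Proof of proposition 4.5.** For pairwise disjoint sets, put
$$I(A:B\mid C)=\rho(A\cup C)+\rho(B\cup C)-\rho(C)-\rho(A\cup B\cup C)\ \ge0 .$$
As for conditional mutual information,
$$I(A:B\cup B'\mid C)=I(A:B'\mid C)+I(A:B\mid B'\cup C).$$
Consequently, an equation $I(A:B\mid C)=0$ remains true when elements of $A$ or $B$ are discarded or moved into $C$. We call this *weakening*.

By lemma 3.2 with $h=6$, partition $W$ into at most $64$ pieces of size at most $s/10$. Every union of pieces has order at most $d$. Fix a piece $Q$, and a union $X$ of other pieces with $7s/10\le|X|\le8s/10$.

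Call $D\subseteq Q$ a *separator* if $I(D:Q\setminus D\mid X)=0$. Equivalently, $D$ attains the minimum value $\rho(X)+\rho(X\cup Q)$ of the submodular function
$$D\mapsto\rho(X\cup D)+\rho(X\cup(Q\setminus D)).$$
So separators are closed under union, intersection and complement in $Q$. Each satisfies $\rho(X\cup D)\le2d$, and hence $\rho(D)\le3d$. It suffices to show that $A\cap Q$ is a separator whenever $A$ is loose. Summing over the pieces then gives the bound $192d$.

*Case (L1).* Let $A=W\cap W'$, and put $X_1=X\cap W'$ and $X_2=(X\cup Q)\cap W'$. Both have size between $s/5$ and $9s/10$. These sets and their complements in $W'$ have order at most $d+r_0$. By (C1), and (U) for $W'$,
$$I(A\cap Q:V\setminus W'\mid X_1)=\rho(X_2)-\rho(W'\setminus X_2)+\rho(W'\setminus X_1)-\rho(X_1)=0 .$$
Both $X\setminus X_1$ and $Q\setminus A$ lie outside $W'$. Weakening gives $I(A\cap Q:Q\setminus A\mid X)=0$.

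*Case (L2).* Here $|X\setminus A|\ge s/5$. Choose a union $U\subseteq X$ of pieces such that $X_1=U\setminus A$ has size between $s/10$ and $s/5$. Put $B=W\setminus(A\cup X_1)$, so that $3s/10\le|B|\le9s/10$. The sets $X_1$ and $B$ have order at most $d+r_0$, and their complements in $W$ have order at most $\ell$. By (U), $\rho(X_1\cup A)=\rho(B)$ and $\rho(B\cup A)=\rho(X_1)$. Therefore
$$I(A:B\mid X_1)+I(A:X_1\mid B)=2\bigl(\rho(W\setminus A)-\rho(W)\bigr)\le0 .$$
Thus $I(A:B\mid X_1)=0$, and weakening again shows that $A\cap Q$ is a separator.

Finally, let $W,W'$ be uniform of size $s$. If $|W\cap W'|\ge s/2$, then (L1) applies. Otherwise (C2) gives $\rho(W\setminus W')\le\rho(W)$ or $\rho(W'\setminus W)\le\rho(W')$, so (L2) applies in one of the two sets. ∎

**Proof of theorem 4.6.** Parts are smaller than the set they split. So all members of size $s$ are known when that size is treated, and invariance follows by descending induction. In (R3), $W\cap W'$ is a non-empty proper subset of $W$, so the rule does give a split. Its condition is tested by comparing sizes and orders.

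The rules other than (R1) give splits of width at most some $K$ depending only on $k$. Rule (R1) does not increase orders. Hence all members of $\mathcal W$ have order at most $K$. The splits from (R1) then have boundedly many parts of order at most $K$, so they too have bounded width.

Two distinct sets of the same size that reach (R4) are disjoint, since otherwise (R3) would apply to one of them by proposition 4.5. So (R4) produces at most $n$ splits for each size, and at most $n^2$ in all. Every member of $\mathcal W$ is obtained from $V$, or from a part of one of these splits, by the single-valued rules (R0)–(R3). Each such starting set yields fewer than $2n$ sets. Hence $|\mathcal W|=O(n^3)$, and each member is treated efficiently. ∎

### A.4 Proofs for section 5

**Proof of lemma 5.1.** Let $\mathbb K$ be the algebraic closure of $\mathbb F_2$. Extend $g$ multilinearly, so that argument $i$ may be any vector in $\mathbb K^{\Sigma_i}$. Let $r$ be the largest of the ranks, attained at $J$. The case $r=0$ is trivial. Write $g=\sum_{t\le r}a_tb_t$, with linearly independent forms $a_t$ in the arguments in $J$, and linearly independent forms $b_t$ in the others.

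*A bounded set of test arguments.* Regard the $a_t$ as polynomials, whose monomials are the assignments to $J$. After a change of basis they have distinct leading monomials $\alpha_1,\dots,\alpha_r$. Choose $S_1\subseteq J$ of size less than $r$ on which the $\alpha_t$ are pairwise different.

The matrix $(a_t(\alpha_u|_{S_1},\cdot))_{t,u}$ has polynomial entries in the arguments in $J\setminus S_1$. Its determinant is non-zero. Indeed, after multiplying column $u$ by the monomial $\alpha_u|_{S_1}$, row $t$ consists of terms of $a_t$, and the leading term occurs only on the diagonal. So the product of the leading monomials cannot cancel. Choose $S_2$ in the same way for the $b_t$, and let $O=[m]\setminus(S_1\cup S_2)$.

We obtain $r$ assignments to $S_1$, the *test rows*, and $r$ assignments to $S_2$, the *test columns*. Let $B(y)$ be the $r\times r$ matrix of the values of $g$ on them, with $y$ in the arguments in $O$. Since $\mathbb K$ is infinite, $B(e)$ is invertible for some $e=(e_i)_{i\in O}$.

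*Commuting matrices.* For any $Z\subseteq O$, the bilinear form between the arguments in $S_1\cup Z$ and the rest has rank at most $r$. The test rows and columns, extended by $e$, therefore span all its rows and columns.

Taking $Z=\emptyset$ and $Z=O$ shows that $g(s_1,y,s_2)=\xi(s_1)B(y)\zeta(s_2)$, for vectors $\xi(s_1),\zeta(s_2)$ independent of $y$. So it suffices to find symmetries of $B$. Put
$$A_i(a)=B(a\text{ in argument }i,\ e\text{ elsewhere})\,B(e)^{-1}.$$
Taking $Z=\{i\}$ shows that $B(y)=A_i(y_i)B(y')$, where $y'$ is $y$ with $y_i$ replaced by $e_i$. Hence
$$B(y)=\Bigl(\prod_{i\in O}A_i(y_i)\Bigr)B(e),$$
with the factors in any order. In particular $A_i(a)$ and $A_j(b)$ commute for $i\ne j$.

*Finitely many classes.* For $i\in O$, consider the form for $Z=\{i\}$, and its rows $(u,a)$ with $u$ a test row and $a\in\Sigma_i$. Let $R_i\subseteq\mathbb F_2^{[r]\times\Sigma_i}$ be the space of linear relations among these rows. Classify $O$ by the pair $(\Sigma_i,R_i)$, and make each element of $S_1\cup S_2$ a class of its own. The number of classes is bounded.

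Let $i\ne j$ lie in one class. For argument $i$ we have the relations
$$\operatorname{row}(u,a)=\sum_{u'}A_i(a)_{uu'}\operatorname{row}(u',e_i),$$
which belong to $R_i\otimes\mathbb K$. They therefore hold for argument $j$ as well, with the same vector $e_i$. Evaluating on the test columns gives $A_j(a)=A_i(a)U$, where $U=A_j(e_i)$. Since $U$ commutes with $A_i(a)$,
$$A_i(a)A_j(b)=A_j(b)A_i(a)=A_i(b)A_i(a)U=A_i(b)A_j(a).$$
So exchanging arguments $i$ and $j$ preserves $B$, and hence $g$. ∎

**Proof of theorem 5.2.** Compute the family of theorem 4.6. By theorem 3.1 there is $M\ge2$, depending only on $k$, that bounds the index of every singleton, of every union of parts of a split, and of their complements. The relation $\equiv_Q$ is definable. So for these sets we can efficiently find representatives of $\mathcal N(Q)$ and the maps induced by union.

A *numbering* of $Q$ is an injection $\lambda:\mathcal N(Q)\to[M]$. For each $W\in\mathcal W$ and each numbering $\lambda$ of $W$, we construct a diagram $D(W,\lambda)$ on $W$ that evaluates every $A\subseteq W$ to $\lambda([A])$. Its code will be an invariant of the set system together with $W$ and $\lambda$. We compare diagrams by their codes, lexicographically, and induct on $|W|$. For singletons there is only one choice.

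*Ordered splits.* Consider a split of $W$ with an ordering $P_1,\dots,P_m$ of its parts, and put $U_i=P_1\cup\dots\cup P_i$. Let $E_1(\mu)=D(P_1,\mu)$. For $i>1$ and a numbering $\mu$ of $U_i$, let $E_i(\mu)$ be a least diagram whose root has children $E_{i-1}(\mu')$ and $D(P_i,\mu'')$. Here $\mu',\mu''$ range over all numberings. The table at the root is induced by $\mathcal N(U_{i-1})\times\mathcal N(P_i)\to\mathcal N(U_i)$, with unused entries set to $1$.

Let $c_P(\mu)$ be the code of $D(P,\mu)$, and let $\gamma:\prod_i\mathcal N(P_i)\to\mathcal N(W)$ be induced by union. The map $\gamma$ determines each $\mathcal N(U_i)$ as a quotient of $\prod_{j\le i}\mathcal N(P_j)$. Hence the code of $E_m(\lambda)$ depends only on the isomorphism type of the ordered data
$$(\gamma,\lambda,c_{P_1},\dots,c_{P_m}).\tag{$*$}$$

*Choosing the ordering.* The *key* of a part $P$ is the increasing list of the distinct values of $c_P$. Let $o_P(\mu)$ be the position of $c_P(\mu)$ in this list. For distinct parts $P,P'$, a *swap* is a bijection $\sigma:\mathcal N(P)\to\mathcal N(P')$ such that:

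- replacing the arguments $(a,a')$ at $P,P'$ by $(\sigma^{-1}a',\sigma a)$ preserves $\gamma$;
- $o_P(\mu\sigma)=o_{P'}(\mu)$ for every numbering $\mu$ of $P'$.

Write $P\sim P'$ if $P=P'$ or a swap exists. Conjugating one swap by another shows that $\sim$ is an equivalence relation. It is invariant. It is also efficiently computable, since the first condition only compares classes in $\mathcal N(P\cup P')$.

The relation $\sim$ has boundedly many classes. To see this, identify each $\mathcal N(P)$, and also $\mathcal N(V\setminus W)$, with an initial segment of $[M]$. Membership in $\mathcal S$ is a function of these arguments that satisfies the hypothesis of lemma 5.1. Refine the resulting classes by the functions $o_P$, of which there are boundedly many. Parts in the same refined class are $\sim$-equivalent.

For each ordering of the $\sim$-classes, list the parts class by class, and within a class by key, breaking ties arbitrarily. If $P\sim P'$ and their keys agree, a swap also carries $c_P$ to $c_{P'}$. So tie-breaking does not affect the isomorphism type of $(*)$. Let $D(W,\lambda)$ be a least $E_m(\lambda)$ over all splits of $W$ and all orderings of their classes. Its code is invariant, and it is computed efficiently.

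Finally, number the class of members of $\mathcal S$ in $\mathcal N(V)$ by $1$ and the class of non-members by $2$. Output $D(V,\lambda)$ with accepting state $1$. Isomorphic inputs give equal codes by invariance. Conversely, a code determines the coloured set system up to isomorphism. ∎

### A.5 Proofs for section 6

**Proof of corollary 6.1.** Let the structure have universe $A$ and relations $R_1,\dots,R_q$ of arity at most $a\ge1$, with constants treated as unary relations. Take the ground set $(A\times[a])\cup\{z_0,\dots,z_q\}$. Colour each pair by its second coordinate, and give each $z_j$ a colour of its own. The family consists of the sets
$$\{z_0\}\cup(\{u\}\times[a])\quad(u\in A),\qquad\{z_j,(u_1,1),\dots,(u_b,b)\}\quad((u_1,\dots,u_b)\in R_j).$$
Isomorphisms of these set systems correspond exactly to isomorphisms of the structures.

Elements of $\Phi(t)$ are copies of nodes of $t$. Attach the corresponding ground elements to those nodes as new leaves, and attach the $z_j$ at the root. The family is CMSO-definable on this tree, so it is recognised by a tree automaton computable from $\Phi$ [7]. Absorbing the nodes and labels of $t$ into the tables gives a diagram with boundedly many states. Apply theorem 5.2 and restrict the order of the leaves to $A\times\{1\}$. ∎

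**Proof of proposition 6.2.** The matrix $H$ has at most $4^n$ minors, each of degree at most $n^2$. Substitute independent random elements of $\mathbb F_{2^{4n+1}}$ for the variables. By the Schwartz–Zippel lemma, with probability at least $\frac12$ all non-zero minors remain non-zero.

For any substitution, the resulting cut-rank function is computable in polynomial time and has branch-width at most $k$. The algorithm of Oum and Seymour [18] applies to integer-valued symmetric submodular functions with value $0$ on $\emptyset$ and at most $1$ on singletons. It finds a branch-decomposition of width at most $3k+1$ in fixed-parameter time. Root this tree.

For each node set $Y$, the classes in $\mathcal N(Y)$ can be read from the list of $\mathcal S$, since all subsets that are not of the form $S\cap Y$ with $S\in\mathcal S$ form one class. If every index respects the bound of theorem 3.1 for order $3k+1$, these classes are the states of the required diagram. Otherwise repeat. The expected number of trials is at most two. The set system in the proof of corollary 6.1 can be listed from the structure, which gives the last assertion. ∎

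**Proof of corollary 6.3.** In part 1, compute clique-width terms of bounded width by [18], and translate $\varphi$ into a tree automaton on them [7, 8]. This gives diagrams for the two families of solutions.

In part 2, the sets of input gates that make a circuit accept are MSO-definable in the circuit. A tree-decomposition [5] again gives a diagram, whose ground set is the set of inputs.

In part 3, the input is already a diagram whose tree is a caterpillar. In each case apply theorem 5.2 with a common bound on the number of states. ∎

**Proof of corollary 6.4.** Let $(h_v)_{v\in V}$ be the columns of the representation, or of a parity-check matrix of the code. Compute a branch-decomposition of width at most $k$ by [12], and root it. For each node set $Y$, the space
$$B_Y=\langle h_v:v\in Y\rangle\cap\langle h_v:v\notin Y\rangle$$
has dimension at most $k$. If $Y$ has children $Y_1,Y_2$, and $x_i\in\langle h_v:v\in Y_i\rangle$ satisfy $x_1+x_2\in B_Y$, then $x_i\in B_{Y_i}$ for $i=1,2$.

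For the independent sets of the matroid, the state of $X$ at $Y$ is a rejecting state if $X\cap Y$ is dependent. Otherwise it is the subspace $\langle h_v:v\in X\cap Y\rangle\cap B_Y$. By the preceding observation, the states at the children determine the state at $Y$.

For a word $c$, the state is $\sum_{v\in Y}c_vh_v$ if this vector lies in $B_Y$, and a rejecting state otherwise. Encode the code on $(V\times\mathbb F_q)\cup\{z_0,z_1\}$, colouring pairs by their second coordinate and each $z_i$ by a colour of its own. Use the sets $\{z_0\}\cup(\{v\}\times\mathbb F_q)$ for $v\in V$, and $\{z_1\}\cup\{(v,c_v):v\in V\}$ for codewords $c$. Isomorphisms are then exactly the permutation equivalences.

In both cases the number of states is bounded in terms of $q$ and $k$, and theorem 5.2 applies. ∎
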